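\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\title{The growth rate in Feige's grid problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lipschitz bijections, integer lattice, prescribed Jacobian, dyadic decomposition}

\begin{document}

\begin{abstract}
We prove that, for $d\ge2$, any $n^d$ points of $\Z^d$ can be mapped bijectively onto $\{1,\dots,n\}^d$ with Lipschitz constant $O((\log n)^{1/d})$, and that some sets require a constant at least $(\log n)^{c_d}$ with $c_d>0$. The worst-case constant in Feige's problem, previously known to be unbounded and $O(n)$, therefore grows polylogarithmically.
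\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

U.~Feige asked whether every set of $n^2$ points of the planar integer lattice can be rearranged into an $n\times n$ square while stretching distances by a bounded factor \cite[Problem~2.12]{MN11}. In dimension $d$, writing $[n]=\{1,\dots,n\}$, the quantity of interest is
\[
F_d(n):=\sup_{S\subset\Z^d,\ \#S=n^d}\ \min\bigl\{\Lip(g):\ g\colon S\to[n]^d\text{ is a bijection}\bigr\}.
\]
Nothing is assumed about the shape of $S$, and nothing is required of $g^{-1}$.

The question is related to the prescribed Jacobian equation. Burago and Kleiner \cite{BuK98} and McMullen \cite{McM98} constructed densities, bounded above and below, which are not Jacobians of bi-Lipschitz maps. Dymond, Kalu\v{z}a and Kopeck\'a \cite{DKK18} extended this obstruction to maps which may fold, and deduced that $F_d$ is unbounded for every $d\ge2$.

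How fast, then, does $F_d(n)$ grow? The proof in \cite{DKK18} relies on compactness and Baire category and gives no rate, while an arbitrary bijection shows that $F_d(n)\le\sqrt d\,n$. The absence of a non-trivial bound in either direction is the starting point of Dymond's paper \cite{Dym20}, which obtains an upper bound of order $\log n$ for \emph{random} subsets of a finite grid. We know of no published improvement in the worst case. We show here that $F_d(n)$ lies between two powers of $\log n$. In the plane, for large $n$,
\[
(\log n)^{1/720}\le F_2(n)\le C\sqrt{\log n}.
\]

The upper bound is proved in Sections~\ref{sec:results} and~\ref{sec:upper}. A measure on a cube can be made uniform by correcting the mass defect between the two halves of each dyadic box, one box at a time. This scheme goes back to \cite{AKT84} and, in the form that we use, to Rivi\`ere and Ye \cite{RY96}. It was applied to Feige's problem, together with Hall's theorem, in \cite{Dym20}. Its cost is exponential in the sum of the defects along a chain of nested boxes, and for a general set this is far too large. Our contribution is a preliminary step: after $S$ is wrapped randomly around a torus, in such a way that of order $\log n$ independent pieces overlap, all these sums are bounded.

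The lower bound is proved in Section~\ref{sec:lower}. Its outline comes from \cite{DKK18}. One splits the map into bi-Lipschitz sheets over a small ball, an idea related to \cite{BoK02}, and applies the stretching argument of \cite{BuK98,McM98} to all the sheets together. For homeomorphisms the stretching argument was made quantitative in \cite{DK23}. In the presence of folds we need two further ingredients. The sheets must be found within polynomially many scales, and the oscillations of the density on different sheets must be prevented from cancelling.

The two exponents that we obtain do not match, and we do not determine the optimal one. Section~\ref{sec:discussion} comments on this gap.

\section{Bijections onto the grid}\label{sec:results}

The dimension $d\ge2$ is fixed, and $C,c$ denote positive constants which depend only on $d$ and may change from line to line. We write $|\cdot|$ for the Euclidean norm and for Lebesgue measure, and $B(x,r)$ for an open ball.

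\subsection{Statement of the results}

The known result is the following.

\begin{theorem}[Unboundedness, \cite{DKK18}]
We have $\sup_nF_d(n)=+\infty$.
\end{theorem}

We complement it with two estimates.

\begin{theorem}[Upper bound]\label{thm:upper}
For every $n\ge2$ and every $S\subset\Z^d$ with $\#S=n^d$, there is a bijection $g\colon S\to[n]^d$ such that
\[
\Lip(g)\le C(\log n)^{1/d}.
\]
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
For every sufficiently large $n$ there is $S\subset\Z^d$ with $\#S=n^d$ such that every bijection $g\colon S\to[n]^d$ satisfies
\[
\Lip(g)\ge(\log n)^{c_d},\qquad c_d:=\frac1{10(d+1)(d+2)(d+4)}.
\]
\end{theorem}

\begin{remark}[No bound on the inverse]
Theorem~\ref{thm:upper} has no bi-Lipschitz version. If $S$ consists of $n^d$ consecutive points on a line, a comparison of diameters gives $\Lip(g^{-1})\ge cn^{d-1}$ for every bijection $g$.
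\end{remark}

\subsection{A transport theorem}

Theorem~\ref{thm:upper} is a consequence of a statement about measurable sets.

\begin{theorem}[Transport up to scale $2^{-k}$]\label{thm:transport}
Let $E\subset\R^d$ be a bounded Borel set with $|E|=1$, and let $k\ge1$ be an integer. There is $T\colon\R^d\to[0,1]^d$ with $\Lip(T)\le Ck^{1/d}$ such that, for every Borel set $E'\subset E$,
\begin{equation}\label{eq:hall}
\bigl|\{y\in[0,1]^d:\ \dist(y,T(E'))\le C2^{-k}\}\bigr|\ge|E'|.
\end{equation}
\end{theorem}

We first deduce the upper bound.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Apply Theorem~\ref{thm:transport} with $E=\frac1n(S+[0,1)^d)$ and $k=\lceil\log_2n\rceil$. Join $x\in S$ to $z\in[n]^d$ whenever $|z-nT(x/n)|\le C_0k^{1/d}$.

Let $S'\subset S$ and $E'=\frac1n(S'+[0,1)^d)$. The set in \eqref{eq:hall} has measure at least $\#S'/n^d$, so it meets at least $\#S'$ of the cubes $\frac1n(z-[0,1]^d)$, $z\in[n]^d$. For each such $z$ there is $x\in S'$ with
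\[
|z-nT(x/n)|\le\sqrt d+Cn2^{-k}+\sqrt d\,\Lip(T).
\]
Hence Hall's condition holds if $C_0$ is large enough, and Hall's marriage theorem gives a bijection $g$ with each $x$ joined to $g(x)$. Distinct $x,x'\in S$ satisfy $|x-x'|\ge1$, so
\[
|g(x)-g(x')|\le\Lip(T)|x-x'|+2C_0k^{1/d}\le Ck^{1/d}|x-x'|.\qedhere
\]
\end{proof}

\section{Construction of the transport map}\label{sec:upper}

The \emph{box of level $0$} is $[0,1)^d$. The boxes of level $j+1$ are obtained by cutting each box $Q$ of level $j$ into two equal half-open boxes $Q^+$ and $Q^-$, the coordinate directions being used cyclically. The sides of a box of level $j$ are within a factor $2$ of each other and of $2^{-j/d}$. The boxes of level $dk$, called \emph{leaves}, are cubes of side $2^{-k}$. The \emph{branch} of a leaf is the chain $Q_0\supset\dots\supset Q_{dk-1}$ of the larger boxes which contain it.

For a measure $\nu$ on $[0,1)^d$, we define the \emph{defect} of a box $Q$ by
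\[
\delta\nu(Q):=\int\psi_Q\,d\nu,\qquad\psi_Q:=\frac{\mathbf 1_{Q^+}-\mathbf 1_{Q^-}}{|Q|}.
\]
We denote by $\nu_j$ the measure which has constant density $\nu(Q)/|Q|$ on each box $Q$ of level $j$.

\subsection{The dyadic correction}

A single defect is removed by the following result, which we have transferred from the unit cube to a box by an affine change of variables.

\begin{lemma}[{\cite[Lemma~2]{RY96}}]\label{lem:RY}
Let $Q$ be a box and $|\eps|\le1/2$. There is a bi-Lipschitz homeomorphism of $\overline Q$ which is the identity on $\partial Q$, has Jacobian $1\pm\eps$ almost everywhere on $Q^\pm$, and has Lipschitz constant at most $1+C|\eps|$.
\end{lemma}

\begin{prop}\label{prop:correction}
Let $\nu$ be a probability measure on $[0,1)^d$ such that
\begin{equation}\label{eq:dini}
\sum_{j=0}^{dk-1}|\delta\nu(Q_j)|\le\frac14\qquad\text{for every branch}.
\end{equation}
Then there is a homeomorphism $\Phi$ of $[0,1]^d$, equal to the identity on the boundary, which pushes $\nu_{dk}$ to Lebesgue measure and satisfies $\Lip(\Phi)\le C$.
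\end{prop}

\begin{proof}
We have $\nu(Q^\pm)/|Q^\pm|=\nu(Q)/|Q|\pm\delta\nu(Q)$. By \eqref{eq:dini}, it follows that $\nu(Q)/|Q|\ge3/4$ for all boxes of level at most $dk$. For a box of level less than $dk$, set $\eps_Q:=\delta\nu(Q)|Q|/\nu(Q)$, so that $|\eps_Q|\le\frac43|\delta\nu(Q)|\le\frac13$.

Let $\Phi_j$ act on each box $Q$ of level $j$ as the map of Lemma~\ref{lem:RY} with $\eps=\eps_Q$. The density of $\nu_{j+1}$ on $Q^\pm$ is $(1\pm\eps_Q)\nu(Q)/|Q|$, so $\Phi_j$ pushes $\nu_{j+1}$ to $\nu_j$. Therefore $\Phi:=\Phi_0\circ\dots\circ\Phi_{dk-1}$ pushes $\nu_{dk}$ to $\nu_0$, which is Lebesgue measure.

The maps $\Phi_i$ with $i>j$ preserve every closed box of level $j$. On a closed leaf with branch $(Q_j)$, the Lipschitz constant of $\Phi$ is thus at most $\prod_j(1+C|\eps_{Q_j}|)\le e^{C/3}$. Splitting a segment at the boundaries of the leaves gives the same bound on $[0,1]^d$.
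\end{proof}

\subsection{Branches as singular integrals}

The sum in \eqref{eq:dini} is the maximum of $\int\cK\,d\nu$ over the \emph{branch kernels}
\begin{equation}\label{eq:kernel}
\cK=\sum_{j=0}^{dk-1}s_j\psi_{Q_j},\qquad s_j\in\{-1,1\},
\end{equation}
of the given branch. Over all branches there are at most $4^{dk}$ such kernels. We estimate them with the Calder\'on--Zygmund theorem.

\begin{theorem}[{See \cite[Theorem~5.3.3]{Gra14}}]\label{thm:CZ}
Let $\cK$ be a bounded, compactly supported function on $\R^d$ such that
\[
\|\widehat\cK\|_\infty\le M,\qquad\sup_{y\ne0}\int_{|x|\ge2|y|}|\cK(x-y)-\cK(x)|\,dx\le M.
\]
Then $\|\cK*u\|_p\le CMp\,\|u\|_p$ for all $2\le p<\infty$ and $u\in L^p(\R^d)$.
\end{theorem}

\begin{lemma}\label{lem:kernel}
Every branch kernel satisfies $\|\cK*u\|_p\le Cp\,\|u\|_p$ for $2\le p<\infty$.
\end{lemma}

\begin{proof}
After a translation we may assume that all the $Q_j$ contain $0$. Put $r_j=2^{-j/d}$. The function $\psi_{Q_j}$ is supported in $B(0,Cr_j)$, has integral $0$ and $L^1$ norm $1$, and satisfies
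\begin{equation}\label{eq:BV}
\|\psi_{Q_j}(\cdot-y)-\psi_{Q_j}\|_1\le C|y|/r_j.
\end{equation}
These properties give $|\widehat{\psi_{Q_j}}(\zeta)|\le C\min\{r_j|\zeta|,(r_j|\zeta|)^{-1}\}$, and summing over $j$ yields $\|\widehat\cK\|_\infty\le C$. If $|x|\ge2|y|$, then $|x|$ and $|x-y|$ are both at least $|y|$. So only the indices with $Cr_j\ge|y|$ contribute to the integral in Theorem~\ref{thm:CZ}, and by \eqref{eq:BV} their total contribution is at most $C$.
\end{proof}

\subsection{Random wrapping}

\begin{prop}\label{prop:wrapping}
Let $E$ and $k$ be as in Theorem~\ref{thm:transport}. There is $f\colon\R^d\to\R^d$ with $\Lip(f)\le Ck^{1/d}$ such that the image $\nu$ of Lebesgue measure on $E$ under $x\mapsto f(x)\bmod\Z^d$ satisfies \eqref{eq:dini}.
\end{prop}

\begin{proof}
\textit{Step 1: the random map.} Let $\Lambda>0$, and tile $\R^d$ by the cubes $P=\ell(z+[0,1)^d)$, $z\in\Z^d$, where $\ell:=2^{d+2}\sqrt d/\Lambda$. Sort these cubes into $2^d$ classes according to $z\bmod2$. Let $\beta_P\colon\R^d\to[0,1]$ be $(2/\ell)$-Lipschitz, equal to $1$ on $P$, and zero outside the concentric open cube of side $2\ell$. Within a class, these larger cubes are disjoint.

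Take independent vectors $\xi_P$, uniformly distributed in $[0,1)^d$, and set
\[
f(x):=\Lambda x+\sum_P\beta_P(x)\,\xi_P.
\]
The sum over one class is $(2\sqrt d/\ell)$-Lipschitz, so the whole sum is $(\Lambda/2)$-Lipschitz. Consequently
\begin{equation}\label{eq:bilip}
\tfrac12\Lambda|x-x'|\le|f(x)-f(x')|\le2\Lambda|x-x'|.
\end{equation}

\smallskip
\textit{Step 2: the contribution of one cube.} Fix a branch kernel $\cK$ and a class, and condition on the vectors $\xi_P$ of all the other classes. If $P$ belongs to the fixed class, the restriction of $f-\xi_P$ to $P$ is now deterministic. By \eqref{eq:bilip}, it pushes Lebesgue measure on $E\cap P$ to a measure whose density $u_P$ satisfies
\[
0\le u_P\le b:=(2/\Lambda)^d,\qquad\int u_P=|E\cap P|,
\]
and is supported in a set of diameter at most $C$.

Let $G_P(\xi):=\int\cK(\xi+w)u_P(w)\,dw$. This function has integral $0$, and its support has diameter at most $C$. The contribution of $P$ to $\int\cK\,d\nu$ is
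\[
X_P=\sum_{z\in\Z^d}G_P(\xi_P-z),
\]
a sum with at most $C$ nonzero terms. Conditionally, the variables $X_P$ of the class are independent and centred. By Lemma~\ref{lem:kernel}, for all integers $p\ge2$,
\[
\mathbb E|X_P|^p\le C^p\|G_P\|_p^p\le(Cp)^p\,b^{p-1}|E\cap P|.
\]

\smallskip
\textit{Step 3: concentration.} Expanding the exponential and using $p^p\le e^pp!$, we obtain for all $\theta>0$ smaller than a constant depending on $d$
\[
\mathbb E\,e^{\theta X_P/b}\le1+\frac{|E\cap P|}b\sum_{p\ge2}(C\theta)^p\le\exp\Bigl(\frac{C\theta^2|E\cap P|}b\Bigr).
\]
Let $X$ be the sum of the $X_P$ over the class. Since $|E|=1$, a sufficiently small choice of $\theta=\theta(d)$ gives
\[
\mathbb P(X>2^{-d-2})\le\exp\Bigl(\frac{C\theta^2-2^{-d-2}\theta}b\Bigr)\le e^{-c\Lambda^d}.
\]
The same bound then holds without the conditioning. Summing over the classes and the branch kernels, we find that \eqref{eq:dini} fails with probability at most $2^d4^{dk}e^{-c\Lambda^d}$. This is less than $1$ when $\Lambda$ is a large enough constant times $k^{1/d}$.
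\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
Take $f$ and $\nu$ from Proposition~\ref{prop:wrapping}, and $\Phi$ from Proposition~\ref{prop:correction}. Extend $\Phi$ to a $C$-Lipschitz map of $\R^d$ commuting with integer translations. The map $\pi(y):=(2\dist(y_i,\Z))_{1\le i\le d}$ is $2$-Lipschitz and $\Z^d$-periodic, and it preserves Lebesgue measure on $[0,1]^d$. Set $T:=\pi\circ\Phi\circ f$.

Given $E'\subset E$, let $U$ be the union of the leaves which meet $f(E')\bmod\Z^d$. Then
\[
|E'|\le\nu(U)=\nu_{dk}(U)=|\Phi(U)|\le|\pi(\Phi(U))|.
\]
Every point of $\pi(\Phi(U))$ is within $C2^{-k}$ of $T(E')$, so \eqref{eq:hall} follows.
\end{proof}

\section{A polylogarithmic obstruction}\label{sec:lower}

In this section $L$ is an even integer, always assumed large enough in terms of $d$. We set
\begin{gather*}
K:=L^{d+1},\qquad J:=K^{2(d+2)(d+4)},\qquad H:=J(J+1),\qquad R:=J^6,\\
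\eps:=K^{-2d-4},\qquad a_j:=R^{-j},\qquad b_j:=J^5a_j=a_{j-1}/J,\qquad\tau:=R^{-2J^3}.
\end{gather*}
What matters is that $\log(1/\tau)$ is bounded by a power of $L$. We use the test functions $\phi_{y,t}(z):=(1-|z-y|/t)_+$.

\subsection{Balanced densities}

\begin{definition}[Balancing]
Let $\rho\colon\R^d\to[1/2,1]$ be continuous. An $L$-Lipschitz map $f\colon\R^d\to\R^d$ \emph{balances} $\rho$ if there are an open cube $\Omega\subset(0,2)^d$ and a ball $B_0$ of radius $L^{-d}$ such that $f(\partial\Omega)\cap B_0=\emptyset$ and
\begin{equation}\label{eq:balance}
\Bigl|\int_\Omega\phi_{y,t}(f(x))\rho(x)\,dx-\int_{\R^d}\phi_{y,t}\Bigr|\le\tau t^{d-1}
\end{equation}
whenever $t\ge\tau$ and $B(y,t)\subset B_0$.
\end{definition}

\begin{theorem}\label{thm:density}
There is a continuous $\rho\colon\R^d\to[1/2,1]$ which is not balanced by any $L$-Lipschitz map.
\end{theorem}

The lower bound follows by discretisation.

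\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $L$ be the largest even integer with $J^4\le\log n$. For large $n$ we have $\log n\le J^5$, that is, $L\ge(\log n)^{c_d}$. We also have $\tau\ge n^{-1/4}$. Take $\rho$ from Theorem~\ref{thm:density}, and put $D:=\lfloor\sqrt n\rfloor$.

In each block $P=D(z+[0,1)^d)$, $z\in\Z^d$, select $\lfloor\int_P\rho(x/n)\,dx\rfloor$ lattice points. This number lies between $D^d/3$ and $D^d$. Let $N$ be the largest multiple of $D$ such that $[0,N)^d$ contains at most $n^d$ selected points, so that $n-D\le N<2n$. Let $S$ consist of these points, together with enough selected points of $[0,N+D)^d$ to make $\#S=n^d$.

Suppose that $g\colon S\to[n]^d$ is an $L$-Lipschitz bijection. By Kirszbraun's theorem, $x/n\mapsto g(x)/n$ extends to an $L$-Lipschitz map $f$ of $\R^d$. Set
\[
\Omega:=(0,N/n)^d,\qquad Y:=[0,(N+D)/n]^d\setminus\Omega.
\]
The set $Y$ contains $\partial\Omega$ and is covered by $CL^{d^2-1}$ balls of radius $L^{-d-1}$. So the $L^{-d}$-neighbourhood of $f(Y)$ has measure at most $C/L$, and some ball $B_0\subset(0,1)^d$ of radius $L^{-d}$ misses $f(Y)$.

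Let $t\ge\tau$, $B(y,t)\subset B_0$ and $\phi=\phi_{y,t}$. As $g$ is bijective and $\phi$ vanishes on $f(Y)$,
\begin{equation}\label{eq:riemann}
n^{-d}\sum_{x\in S\cap[0,N)^d}\phi(f(x/n))=n^{-d}\sum_{z\in[n]^d}\phi(z/n).
\end{equation}
The right-hand side is within $Ct^{d-1}/n$ of $\int\phi$.

Consider a block $P\subset[0,N)^d$ on which $\phi(f(\cdot/n))$ is not identically zero. The map $g/n$ sends $S\cap P$ into $B(y,2t)$. Since $g$ is injective, there are at most $C(tn/D)^d$ such blocks. On each of them, the sum of $\phi(f(x/n))$ over $S\cap P$ differs from $\int_P\phi(f(x/n))\rho(x/n)\,dx$ by at most $CLD^{d+1}/(nt)+1$. Hence the left-hand side of \eqref{eq:riemann} is within $CLn^{-1/2}t^{d-1}$ of $\int_\Omega(\phi\circ f)\rho$. Since $CLn^{-1/2}\le\tau$, the map $f$ balances $\rho$, a contradiction.
\end{proof}

\subsection{The density}

The density will oscillate in thin slabs at each of the scales $a_1,\dots,a_{J^3}$. A colouring decides which scales are used in which places.

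For an integer $p$ with $0\le pH\le J^3$, the \emph{cells of stage $p$} are the closed cubes of the grid $a_{pH}\Z^d$ contained in $[0,2]^d$. There are at most $2^{J^4/4}$ of them. A \emph{row} is a sequence $q_1,\dots,q_Z$ of $Z:=KJ^4$ consecutive cells in the direction $e_1$.

\begin{lemma}[Colouring]\label{lem:colour}
The cells of stage $p$ can be coloured with the colours $1,\dots,J$ so that the following configuration does not occur: a row $q_1,\dots,q_Z$, a set $I\subset[Z]$ with $\#I=J^4$, and cells $(q'_l)_{l\in I}$ not belonging to the row, such that
\begin{enumerate}
\item $q'_l$ and $q_l$ have the same colour for all $l\in I$;
\item the centres of $q'_l$ and $q'_{l'}$ are at distance at most $K^3a_{pH}|l-l'|$ for all $l,l'\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Colour the cells independently and uniformly, and write $z=J^4$. There are at most $2^{z/4}$ rows, $(eK)^z$ sets $I$, and $2^{z/4}$ choices for the first of the cells $q'_l$. By (2), each subsequent cell has at most $(3K^3\gamma)^d$ choices, where $\gamma$ is the corresponding gap in $I$. The gaps have sum less than $Kz$, so their product is at most $K^z$. For given data, (1) has probability $J^{-z}$, because the $q_l$ are distinct from each other and from all the $q'_{l'}$. The configuration therefore occurs with probability at most
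\[
2^{z/2}(eK)^z(3K^4)^{dz}J^{-z}<1.\qedhere
\]
\end{proof}

Fix such a colouring at every stage. Write each $j\in\{1,\dots,J^3\}$ as $j=pH+\omega J+s$ with $0\le\omega\le J$ and $1\le s\le J$. Let $W_j$ be the union of the cells of stage $p$ and colour $\omega$; it is empty if $\omega=0$. Set
\[
\chi_j(x):=\min\Bigl\{1,\ \Bigl(2-\frac{4\dist(x_2,b_j\Z)}{a_j}\Bigr)_+,\ \frac{\dist(x,\R^d\setminus W_j)}{a_j}\Bigr\}.
\]
Let $\Psi\colon\R\to[1/2,1]$ be $2$-periodic and $1$-Lipschitz, equal to $1/2$ on $[-\frac14,\frac14]$ and to $1$ on $[\frac34,\frac54]$. We define
\[
\rho_0:=1,\qquad\rho_j(x):=(1-\chi_j(x))\rho_{j-1}(x)+\chi_j(x)\Psi(x_1/a_j),\qquad\rho:=\rho_{J^3}.
\]
These functions take values in $[1/2,1]$. Since $\Lip(\rho_j)\le\Lip(\rho_{j-1})+3/a_j$, we have
\begin{equation}\label{eq:coarse}
\Lip(\rho_j)\le4/a_j.
\end{equation}
For $i>j$, the function $\chi_i$ is supported in parallel slabs of thickness $a_i$ and period $b_i=J^5a_i\le a_j$. There are at most $J^3$ such indices, so
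\begin{equation}\label{eq:fine}
\int_V|\rho-\rho_j|\le CJ^{-2}a_j^d\qquad\text{for every ball $V$ of radius $a_j$}.
\end{equation}

\subsection{Decomposition into sheets}

In this subsection $f$ balances $\rho$, with cube $\Omega$ and ball $B_0$, and preimages are taken in $\Omega$. Let $B_1$ be the ball concentric with $B_0$ of radius $r_1:=L^{-d}/100$. Applying \eqref{eq:balance} to $\phi_{y,2t}$ gives
\begin{equation}\label{eq:regular}
|f^{-1}(B(y,t))|\le Ct^d\qquad\text{if $t\ge\tau$ and $B(y,2t)\subset B_0$}.
\end{equation}

Let $B\subset B_0$ be a ball and $V$ a connected component of $f^{-1}(B)$. Then $f(\partial V)$ misses $B$, so the Brouwer degree of $f$ on $V$ is the same at all points of $B$. We call $V$ \emph{essential} if this degree is nonzero. In that case $f(V)=B$ and, by additivity of the degree, $V$ contains an essential component of $f^{-1}(B')$ for every ball $B'\subset B$.

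The next lemma rests on affine approximation of Lipschitz maps, as in \cite{BJLPS99}. We include the argument because we need a polynomial bound on the number of scales.

\begin{lemma}\label{lem:essential}
Suppose that $B(x,t)\subset\Omega$, $f(x)\in B_1$ and $2^J\tau\le t\le r_1/L$. Then $B(x,t)$ contains an essential component of $f^{-1}(B')$ for some ball $B'\subset f(B(x,t))$ of radius at least $2^{-J}t$.
\end{lemma}

\begin{proof}
Start with the closed cube of side $t/\sqrt d$ centred at $x$, and repeatedly subdivide every cube into $K^{2d}$ equal children. Let $M_P$ be the mean of $Df$ over a cube $P$. Its Hilbert--Schmidt norm satisfies $|M_P|^2\le dL^2\le K$. Hence, at one of the first $K^{2d+5}$ subdivisions, the maximum of $|M_P|^2$ over the current generation increases by at most $K^{-2d-4}$. Let $P$ attain the maximum just before this subdivision, and let $t'$ be its side. Since $M_P$ is the average of the $M_{P'}$ over the children $P'$ of $P$,
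\[
\sum_{P'}|M_{P'}-M_P|^2=\sum_{P'}\bigl(|M_{P'}|^2-|M_P|^2\bigr)\le K^{-4}.
\]
Put $\eta=L^{-d}$, and note that $\eta t'\ge\eta K^{-2K^{2d+5}}t/\sqrt d\ge2^{-J}t\ge\tau$.

Consider $\tilde f(w):=f(w)-M_Pw$. Its means over two opposite faces of a child differ by at most $K^{-4}t'$, and its oscillation on a child is at most $CLK^{-2}t'$. Any two children are linked by at most $d$ straight chains of at most $K^2$ children. So the oscillation of $\tilde f$ on $P$ is at most $CLK^{-2}t'\le\eta t'$. In other words, $|f-\alpha|\le\eta t'$ on $P$ for an affine map $\alpha$ with linear part $M_P$.

Let $\sigma\le L$ be the least singular value of $M_P$. The set $f(P)$ is covered by $C(L/(\sigma+\eta))^{d-1}$ balls of radius $(\sigma+\eta)t'$ centred in $f(P)$. By \eqref{eq:regular}, we get $1\le CL^{d-1}(\sigma+\eta)$, whence $\sigma\ge5\eta$.

Let $B'$ be the ball of radius $\eta t'$ around the image under $\alpha$ of the centre of $P$. On $\partial P$, the linear homotopy from $\alpha$ to $f$ avoids $B'$. So $f$ has degree $\pm1$ over $B'$ on the interior of $P$. It follows that $B'\subset f(P)$, and that one of the components of $f^{-1}(B')$ inside $P$ is essential.
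\end{proof}

\begin{prop}[Sheets]\label{prop:sheets}
There are a ball $B=B(y_0,r)\subset B_1$ with $\kappa:=R^{-3H}r\ge R^{-J^3}$, an integer $1\le m\le K$, disjoint open sets $U_1,\dots,U_m\subset\Omega$, and $K$-Lipschitz maps $h_1,\dots,h_m\colon\R^d\to\R^d$ such that
\begin{enumerate}
\item[(a)] $f^{-1}(B)\subset\bigcup_iU_i$, and $f(U_i)\supset B$ for each $i$;
\item[(b)] $|x-h_i(f(x))|\le\kappa$ for $x\in U_i\cap f^{-1}(B)$;
\item[(c)] $B(x,r/L)\subset U_i$ for $x\in U_i\cap f^{-1}(B)$.
\end{enumerate}
\end{prop}

\begin{proof}
For a ball $B'\subset B_1$ of radius at least $\tau$, let $\cN(B')$ be the number of essential components of $f^{-1}(B')$. This number does not decrease when $B'$ shrinks. Each essential component has measure at least $L^{-d}|B'|$, so $\cN(B')\le CL^d\le K$ by \eqref{eq:regular}.

Start from $B_1$. As long as the current ball contains a ball of at least $R^{-5H}$ times its radius with a larger value of $\cN$, pass to that ball. After at most $K$ steps we stop, at a ball $B^*=B(y_0,8r)$ with
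\[
R^{-5H}r\ge R^{-5H(K+1)-1}\ge R^{-J^3}.
\]
Let $U_1,\dots,U_m$ be the essential components of $f^{-1}(B^*)$. Set $B=B(y_0,r)$ and $s=R^{-4H}r$.

Consider a ball $B(y,t)\subset B^*$ with $t\ge s$. Since $\cN(B(y,t))=m$, each $U_i$ contains exactly one essential component of $f^{-1}(B(y,t))$. We claim that
\begin{equation}\label{eq:claim}
\text{every component of $f^{-1}(B(y,t))$ which meets $f^{-1}(B(y,t/2))$ is essential.}
\end{equation}
Indeed, such a component $V$ contains a ball of radius $t/(2L)$. By Lemma~\ref{lem:essential}, it contains an essential component over a ball $B'\subset B(y,t)$ of radius at least $2^{-J}t/(2L)\ge8R^{-5H}r$. If $V$ were not essential, we would have $\cN(B')\ge m+1$, contrary to the choice of $B^*$.

Applying \eqref{eq:claim} to $B^*$ gives (a). The set $f^{-1}(B)$ is nonempty by \eqref{eq:balance}, so $m\ge1$. The ball in (c) is connected and is mapped into $B^*$. It therefore misses $\partial\Omega$ and lies in $U_i$.

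Now let $x,x'\in U_i\cap f^{-1}(B)$, and put $t=3|f(x)-f(x')|+s\le7r$. By \eqref{eq:claim} and the uniqueness noted before it, $x$ and $x'$ lie in the same component $V$ of $f^{-1}(B(f(x),t))$. Since $V$ is connected, its $(t/L)$-neighbourhood has measure at least $c|x-x'|(t/L)^{d-1}$. This neighbourhood is contained in $f^{-1}(B(f(x),2t))$, so \eqref{eq:regular} yields
\begin{equation}\label{eq:colip}
|x-x'|\le CL^{d-1}\bigl(|f(x)-f(x')|+s\bigr).
\end{equation}
For $y$ in a maximal $s$-separated subset of $B$, choose $h_i(y)\in U_i\cap f^{-1}(y)$. By \eqref{eq:colip} this map is $K$-Lipschitz, and we extend it to $\R^d$ by Kirszbraun's theorem. Using \eqref{eq:colip} again, we get $|x-h_i(f(x))|\le2Ks\le\kappa$, which is (b).
\end{proof}

\subsection{An approximate translation}

The following is a version of the stretching argument of \cite{BuK98,McM98}.

\begin{lemma}\label{lem:translation}
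Let $u$ be a $K^3$-Lipschitz map from $\R^d$ to a Euclidean space, let $z\in\R^d$, and let $j_0\ge0$ be an integer. There are an index $j_0<j\le j_0+J$, a vector $v$, and a point $x^*\in B(z,4a_{j_0})$ with $x^*_1\in2a_j\Z$ and $x^*_2\in b_j\Z$, such that
\[
|u(x+a_je_1)-u(x)-v|\le\eps a_j\qquad\text{for all }x\in B(x^*,a_j/2).
\]
\end{lemma}

\begin{proof}
For $j\ge j_0$, set
\begin{gather*}
w_j(x):=\frac{u(x+a_je_1)-u(x)}{a_j},\\
G_j:=\{x:|x-z|\le4a_{j_0}-4a_j\},\qquad\sigma_j:=\max_{G_j}|w_j|.
\end{gather*}
The map $w_j$ is $(2K^3/a_j)$-Lipschitz, and $\sigma_j\le K^3$. So there is $j_0<j\le j_0+J$ with $\sigma_j^2-\sigma_{j-1}^2\le K^6/J$. Choose $z'\in G_{j-1}$ such that $w:=w_{j-1}(z')$ has norm $\sigma_{j-1}$. Then choose $z''$ within distance $b_j$ of $z'$, with $z''_1\in2a_j\Z$ and $z''_2\in b_j\Z$.

Let $x\in B(z'',a_j)$. Then $|x-z'|\le2b_j$, so $|w_{j-1}(x)-w|\le4K^3/J$. The points $x+la_je_1$, $0\le l<R$, belong to $G_j$, and the average of $w_j$ over them is $w_{j-1}(x)$. Hence
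\[
\frac1R\sum_{l=0}^{R-1}|w_j(x+la_je_1)-w|^2\le\sigma_j^2-|w|^2+2|w|\,|w_{j-1}(x)-w|\le\frac{9K^6}J.
\]
Averaging over $x$, we find an even $l$ such that, with $x^*:=z''+la_je_1\in G_j$, the mean of $|w_j-w|^2$ over $B(x^*,a_j)$ is at most $18K^6/J$.

Suppose that $|w_j-w|>\eps$ at some point of $B(x^*,a_j/2)$. Then $|w_j-w|>\eps/2$ on a ball of radius $\eps a_j/(4K^3)$, and the mean is at least $(\eps/2)^2(\eps/(4K^3))^d$. As $J=(K^4/\eps)^{d+2}$, this exceeds $18K^6/J$. So the lemma holds with $v=a_jw$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:density}}

\begin{proof}
Suppose that $f$ balances the density $\rho$ constructed above, and take the objects given by Proposition~\ref{prop:sheets}. We shall find two test functions which are translates of each other but receive different masses.

\smallskip
\textit{Step 1: isolating the first sheet.} Choose $x_0\in U_1$ with $f(x_0)=y_0$. Choose the stage $p$ for which $\ell:=a_{pH}$ satisfies
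\[
R^{-H-2}r<\ell\le R^{-2}r.
\]
Then $a_{(p+1)H}>R^{-2H-2}r\ge R^{-J^3}$, so $(p+1)H\le J^3$. Let $q_1,\dots,q_Z$ be a row of stage $p$ with $x_0\in q_1$, and let $z_l$ be the centre of $q_l$. The row lies in $B(x_0,r/R)$. By (c) it is contained in $U_1$, and $f$ maps it into $B(y_0,r/2)$.

For $i\ge2$, put $z_{i,l}:=h_i(f(z_l))$. By (a), (b) and (c), every cell which meets $B(z_{i,l},\ell)$ lies in $U_i$, and hence does not belong to the row. Moreover $|z_{i,l}-z_{i,l'}|\le KL\ell|l-l'|$. By Lemma~\ref{lem:colour}, for each $i\ge2$ there are fewer than $J^4$ indices $l$ such that $B(z_{i,l},\ell)$ meets a cell of the same colour as $q_l$. Since $(m-1)J^4<Z$, there is an index $l$ for which this happens for no $i\ge2$.

Fix this $l$, let $\omega$ be the colour of $q_l$, and put $j_0:=pH+\omega J$. Then $a_{j_0}\le R^{-J}\ell$, and for $j_0<j\le j_0+J$ we have
\begin{equation}\label{eq:isolated}
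q_l\subset W_j,\qquad W_j\cap B(z_{i,l},\ell)=\emptyset\quad(2\le i\le m).
\end{equation}

\smallskip
\textit{Step 2: two test functions.} Apply Lemma~\ref{lem:translation} at $z=z_l$ to the $K^3$-Lipschitz map
\[
u:=(f,\ h_1\circ f,\ \dots,\ h_m\circ f).
\]
We obtain $j$, $x^*$ and $v=(v_0,v_1,\dots,v_m)$. Write $a=a_j$, and note that $a\ge R^{-J^3}$ and $\kappa\le R^{2-H}a\le\eps a/2$. Set
\[
y:=f(x^*),\qquad y':=y+v_0,\qquad\lambda:=\frac a{20K},\qquad\phi:=\phi_{y,\lambda},\qquad\phi':=\phi_{y',\lambda}.
\]
We have $|y'-f(x^*+ae_1)|\le\eps a$. All the target points used below are within $3La$ of $y\in B(y_0,r/2)$, so they belong to $B$.

Let $V_i$ and $V_i'$ be the subsets of $U_i$ on which $\phi\circ f$ and $\phi'\circ f$, respectively, are positive. Define
\[
I_i:=\int_{V_i}\phi\circ f,\qquad I_i':=\int_{V_i'}\phi'\circ f.
\]
By (b), we have $V_i\subset B(h_i(y),a/16)$ and $V_i'\subset B(h_i(y'),a/16)$. For $i=1$, another use of (b) gives
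\begin{equation}\label{eq:supports}
V_1\subset B(x^*,a/8),\qquad V_1'\subset B(x^*+ae_1,a/8).
\end{equation}
Since $\phi\circ f\ge1/2$ on $B(x^*,\lambda/(2L))\subset U_1$, we also have
\begin{equation}\label{eq:I1}
I_1\ge c(KL)^{-d}a^d\ge K^{-2d}a^d.
\end{equation}

\smallskip
\textit{Step 3: the density on each sheet.} By \eqref{eq:isolated}, \eqref{eq:supports} and the position of $x^*$, we have $\chi_j=1$ on $V_1\cup V_1'$. Thus $\rho_j$ equals $\gamma_1:=1/2$ on $V_1$ and $\gamma_1':=1$ on $V_1'$.

For $i\ge2$, both $V_i$ and $V_i'$ lie in $B(h_i(y),K^2a)$. This ball is contained in $B(z_{i,l},\ell)$, because $|h_i(y)-z_{i,l}|\le4KLa_{j_0}$. By \eqref{eq:isolated}, we have $\rho_j=\rho_{j-1}$ on it. By \eqref{eq:coarse}, $\rho_j$ is there within $4K^2/R\le J^{-2}$ of $\gamma_i=\gamma_i':=\rho_{j-1}(h_i(y))$.

Together with \eqref{eq:fine}, these facts show that, for all $1\le i\le m$,
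\begin{equation}\label{eq:weights}
\Bigl|\int_{V_i}(\phi\circ f)\rho-\gamma_iI_i\Bigr|+\Bigl|\int_{V_i'}(\phi'\circ f)\rho-\gamma_i'I_i'\Bigr|\le CJ^{-2}a^d.
\end{equation}

\smallskip
\textit{Step 4: the volume on each sheet.} Let $x\in V_i$. By (a) there is $\bar x\in V_1$ with $f(\bar x)=f(x)$, and there is $x'\in U_i$ with $f(x')=f(\bar x+ae_1)$. By \eqref{eq:supports}, the conclusion of Lemma~\ref{lem:translation} applies at $\bar x$, and gives
\[
|f(x')-f(x)-v_0|\le\eps a,\qquad|h_i(f(x'))-h_i(f(x))-v_i|\le\eps a.
\]
The second inequality and (b) imply $|x'-x-v_i|\le2\eps a$. Hence $x+v_i\in U_i$ by (c), and
\[
|f(x+v_i)-f(x)-v_0|\le(2L+1)\eps a\le K\eps a.
\]
Since $\phi'=\phi(\cdot-v_0)$ is $(1/\lambda)$-Lipschitz, we get $\phi'(f(x+v_i))\ge\phi(f(x))-20K^2\eps$. Integrating over $V_i$, which has measure at most $a^d$, yields
\begin{equation}\label{eq:volumes}
I_i'\ge I_i-20K^2\eps a^d.
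\end{equation}

\smallskip
\textit{Step 5: conclusion.} Sum over the $m\le K$ sheets, using (a), \eqref{eq:weights} and \eqref{eq:volumes}. With \eqref{eq:I1} and $K^3\eps=K^{-2d-1}$, we obtain
\[
\int_\Omega(\phi'\circ f)\rho-\int_\Omega(\phi\circ f)\rho\ \ge\ \frac12I_1-C\bigl(K^3\eps+KJ^{-2}\bigr)a^d\ \ge\ \frac14K^{-2d}a^d.
\]
On the other hand, $\int\phi=\int\phi'$ and $\lambda\ge\tau$. So \eqref{eq:balance} bounds the left-hand side by $2\tau\lambda^{d-1}\le2R^{-J^3}a^d$, which is a contradiction.
\end{proof}

\section{Folding versus correcting}\label{sec:discussion}

We end with an informal comparison of the two operations in Section~\ref{sec:upper}. Even for a density with values in $[1/2,1]$, the sum of the defects along a branch can be of order $k$. Without wrapping, the product in the proof of Proposition~\ref{prop:correction} then gives only a power of $n$. Wrapping with stretch $\Lambda$ reduces the weight of each piece of $S$ to about $\Lambda^{-d}$, so a piece with such a branch contributes about $k\Lambda^{-d}$. The exponent $1/d$ is therefore the natural limit of an argument which first wraps at a single scale and then makes all these sums small.

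A general Lipschitz map has more freedom, since it may fold and change the relative weights of its sheets at every scale. Theorem~\ref{thm:lower} shows that this freedom can at best lower the exponent. We have not tried to optimise $c_d$, and we do not know whether $F_d(n)=(\log n)^{1/d+o(1)}$.

\end{document}
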